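\documentclass[leqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\eps{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title[Hexagonal ground states near onset]{Hexagonal ground states and the phase diagram\\ of the planar Ohta--Kawasaki energy near onset}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
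We consider the Ohta--Kawasaki energy in the plane, close to the onset of pattern formation. First, we prove that in an explicit range of parameters a hexagonal crystal has less energy per unit area than any other periodic configuration, whatever the size and shape of the period cell. Second, we prove that this range is sharp: the ground state is lamellar on one side of it and uniform on the other. This establishes the asymptotic phase diagram predicted by Choksi, Maras and Williams. The same results hold for the Swift--Hohenberg energy.
\end{abstract}

\maketitle

\section{Introduction}

Phase diagrams of pattern forming systems are usually computed by comparing a short list of periodic candidates. The underlying belief is that an energy which is invariant under all rigid motions selects a perfect crystal, even in an arbitrarily large sample. In more than one dimension, this belief has been justified for few models, see the survey \cite{BlLe15}.

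The Ohta--Kawasaki energy for diblock copolymers \cite{OhKa86} is a standard test case. Periodicity of minimizers in one dimension goes back to M\"uller \cite{Mu93} and to Ren and Wei \cite{ReWe03}. In higher dimensions, Alberti, Choksi and Otto \cite{AlChOt09} proved that sharp interface minimizers distribute their energy uniformly. Stripes were shown to be optimal on thin domains by Morini and Sternberg \cite{MoSt14}, and for isotropic kernels with fast decay by Daneri and Runa \cite{DaRu24}; see also the recent work of Reggiani \cite{Re26} on the global minimality of lamellae. Results on hexagonal order mostly concern systems of points, as in the works of Theil \cite{Th06} and of Bourne, Peletier and Theil \cite{BoPeTh14}. At vanishing volume fraction, Goldman, Muratov and Serfaty \cite{GoMuSe14} reduced the planar Ohta--Kawasaki energy to a Coulomb energy of point charges, for which the optimality of the triangular lattice is the subject of the recent preprints \cite{Op26,MuSi26}.

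The present paper deals with the opposite regime of weak segregation, in which there are neither droplets nor interfaces. Choksi, Maras and Williams \cite{ChMaWi11} derived the phase diagram in this regime from a formal expansion on three Fourier modes, and supported it by simulations. Van den Berg and Williams \cite{BeWi17} rigorously compared branches of periodic solutions with the help of a computer. Criteria for global minimality on a given torus were obtained by Shirokoff, Choksi and Nave \cite{ShChNa15} and, for the uniform state, by Ignat and Zorgati \cite{IgZo20}. To our knowledge, it has remained open whether the hexagonal solution is a global minimizer on arbitrarily large tori, for any parameter in this regime. We prove that it is, in the whole predicted range.

A function on $\R^2$ is called \emph{periodic} if it is invariant under some lattice, which may depend on the function. We write $\av f$ for its mean and $\|f\|=\av{|f|^2}^{1/2}$. For a periodic $\Phi\in H^1_{loc}(\R^2)$ with $\av\Phi=m$, the energy per unit area is
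\[
\cE_{m,\gamma}(\Phi)=\av{\frac1{2\gamma^2}|\nabla\Phi|^2+\frac14(1-\Phi^2)^2+\frac12(\Phi-m)(-\Delta)^{-1}(\Phi-m)}.
\]
Its $H^{-1}$ gradient flow is the equation studied in \cite{ChMaWi11}. We say that $\Phi_0$ is \emph{the ground state} if $\cE_{m,\gamma}(\Phi)\ge\cE_{m,\gamma}(\Phi_0)$ for all such $\Phi$, with equality only when $\Phi=\Phi_0\circ T$ for an isometry $T$ of the plane. By symmetry we take $m\geq0$. For $\gamma>2$ we set, as in \cite{ChMaWi11},
\[
m=\beta m^*,\qquad m^*=\sqrt{\frac{\gamma-2}{3\gamma}},\qquad
\beta_1=\sqrt{\frac{19-6\sqrt6}{29}}\approx0.385,\qquad \beta_2=\sqrt{\frac{45}{37}}\approx1.103.
\]
We fix unit vectors with $k_1+k_2+k_3=0$ and define
\[
V_h(x)=2\cos(k_1\cdot x)+2\cos(k_2\cdot x)+2\cos(k_3\cdot x).
\]
Our main result is the following.

\begin{theorem}\label{thmHex}
Let $K\subset(\beta_1,\beta_2)$ be compact. There exists $\gamma^*=\gamma^*(K)>2$ such that for $\beta\in K$ and $2<\gamma<\gamma^*$, the ground state of $\cE_{m,\gamma}$ exists and is a hexagonal crystal. More precisely, for some $q=1+O((\gamma-2)^2)$, it is a smooth function $\Phi_h$ which has all the symmetries of $V_h(q\sqrt\gamma\,\cdot)$ and satisfies, uniformly in $x$,
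\[
\Phi_h(x)=m-\frac{m^*}5\Big(\beta+\sqrt{5-4\beta^2}\Big)V_h(q\sqrt\gamma\,x)+O\big((\gamma-2)^{3/2}\big).
\]
\end{theorem}

The threshold $\gamma^*$ does not depend on the period cell. Hence, on every torus that carries a copy of $\Phi_h$, the minimizers are exactly these copies. Moreover, the minimal energy on $\R^2/\ell\Z^2$ converges to $\cE_{m,\gamma}(\Phi_h)$ as $\ell\to\infty$, because $\Phi_h$ becomes $\ell\Z^2$-periodic after composition with a linear map $I+O(1/\ell)$.

The next result shows that neither end of the interval can be improved.

\begin{theorem}\label{thmSharp}
Let $K\subset[0,\beta_1)\cup(\beta_2,\infty)$ be compact. There exists $\gamma^*=\gamma^*(K)>2$ such that for $\beta\in K$ and $2<\gamma<\gamma^*$, the ground state of $\cE_{m,\gamma}$ exists. It is a nonconstant periodic function of one variable if $\beta<\beta_1$, and the constant $m$ if $\beta>\beta_2$.
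\end{theorem}

We make no statement at the two values $\beta=\beta_1,\beta_2$, and our proof does not give an explicit $\gamma^*$.

Both theorems are particular cases of a result on the functionals
\begin{equation}\label{eqF}
\cF(u)=\frac1\delta\av{u\,\fm(|D|)u}+\av{W(u)},\qquad \fm(s)=\frac{(1-s^2)^2}{s^{2\sigma}},\qquad W(u)=u^4-bu^3-cu^2,
\end{equation}
where $|D|=\sqrt{-\Delta}$, $\delta>0$ and $\sigma\in\{0,1\}$. A function $u$ is \emph{admissible} if it is periodic, belongs to $H^{2-\sigma}_{loc}$, and has zero mean when $\sigma=1$. Ground states are defined as above. For $\sigma=0$, this is the rescaled Swift--Hohenberg, or Landau--Brazovskii, energy \cite{SwHo77}. With $\rho_*=(21+9\sqrt6)/20$, we consider three regions of the half-plane $b\ge0$, and attach a \emph{pattern} $V$ to each of their points:
\begin{equation}\label{eqRegions}
\begin{aligned}
\Omega_h&=\{-b^2/15<c<\rho_*b^2\},& V&=\tfrac1{60}\big(3b+\sqrt{9b^2+120c}\big)V_h,\\
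\Omega_s&=\{c>\rho_*b^2\},& V&=\sqrt{2c/3}\,\cos x_1,\\
\Omega_0&=\{c<-b^2/15\},& V&=0.
\end{aligned}
\end{equation}

\begin{theorem}\label{thmGeneral}
Let $\sigma\in\{0,1\}$ and let $K\subset\Omega_h\cup\Omega_s\cup\Omega_0$ be compact. There exists $\delta^*=\delta^*(K)>0$ such that for $(b,c)\in K$ and $0<\delta<\delta^*$, the ground state of $\cF$ exists. It has the form $U(q\,\cdot)$, where $q=1+O(\delta^2)$ and $U=V+O(\delta)$ is smooth and has all the symmetries of $V$. In $\Omega_0$ we have $U=0$.
\end{theorem}

Our strategy is taken from the work of Le Coz and Shakarov \cite{LeSh24} on Schr\"odinger ground states on a thin strip (see also Terracini, Tzvetkov and Visciglia \cite{TeTzVi14}). They rescale the problem so that the small parameter becomes a large penalty on $\partial_yu$, and solve the reduced problem on the kernel of $\partial_y$. They then obtain an exact conclusion for a small positive parameter, because all errors are quadratic in a quantity which vanishes on the expected minimizer, and can therefore be absorbed. In \eqref{eqF} the penalized operator is $\Delta+1$. It has no spectral gap in large volume, and the orientation of the crystal may drift from place to place. We therefore replace $\partial_yu$ by the nonlinear quantity
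\[
(\Delta+3)(\Delta+4)(v^2-2v-6),
\]
which singles out the copies of $V_h$ among the solutions of $\Delta v+v=0$, and we replace the transverse Poincar\'e inequality by a rigidity estimate. The reduced problem is solved by writing the energy as a sum of squares, up to errors that can be absorbed.

The paper is organized in the following way. Section \ref{secPrelim} sets up the notation. In Section \ref{secRigid} we prove the rigidity estimate, and in Section \ref{secReduced} we solve the reduced problem. Section \ref{secLimit} treats small $\delta>0$ and contains the proofs of the theorems. Appendix \ref{secBound} provides a local bound on minimizers.

\section{Preliminaries}\label{secPrelim}

We write $L=\Delta+1$, $\partial_\pm=\partial_1\pm i\partial_2$ and $\tau_xf=f(x+\cdot)$. The \emph{spectrum} of a function is the support of its Fourier transform. On functions with spectrum in a fixed compact set, a smooth Fourier multiplier acts as the convolution with a Schwartz function.

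\subsection{Functions with spectrum near the unit circle}
Let $\cA=\{0.99\le|k|\le1.01\}$ and $\omega(x)=(1+|x|)^{-20}$. Let $X$ be the Hilbert space of real functions $\phi$ with spectrum in $\cA$ and $\|\phi\|_X^2=\int\omega\phi^2<\infty$. Its elements are real analytic, and they are reproduced by convolution with a fixed Schwartz function. Hence the derivatives are bounded operators on $X$, and
\begin{equation}\label{eqX}
\|\tau_x\phi\|_X+|\nabla^n\phi(x)|\le C_n(1+|x|)^{10}\|\phi\|_X.
\end{equation}
A bounded sequence in $X$ has a subsequence which converges in $C^\infty_{loc}$ to an element of $X$. \emph{From now on, $v$ denotes a periodic element of $X$, and no constant depends on $v$ or on its lattice.}

We fix two smooth radial multipliers. The first one, $\chi_0$, equals $1$ for $|k|\le1/4$ and is supported in $\{|k|<1/2\}$. The second one, $\chi_1$, equals $1$ on $\cA$ and is supported in $\{1/2<|k|<3/2\}$. We also fix a radial Schwartz function $\varphi\ge0$ with $\hat\varphi(0)=\int\varphi=1$ and spectrum in the unit disc, and set $\varphi_R=R^{-2}\varphi(\cdot/R)$ for $R\ge4$. Since $\varphi$ is a probability density, there exists $c_0>0$ such that
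\begin{equation}\label{eqPhi}
\hat\varphi_R(k)^2\le1-c_0R^2|k|^2\qquad\text{for }|k|\le1/R.
\end{equation}

\subsection{The three patterns}
Let $V$ be $aV_h$, $a\cos x_1$ or $0$, with $a>0$, and let $\Gamma$ be the group of isometries preserving $V$. The frequencies of a $\Gamma$-invariant function have length $0$, $1$, or at least $\sqrt3$, and its part with frequencies of length $1$ is a multiple of $V$.

The set $\cM=\{V\circ T: T\text{ an isometry}\}$ is a compact manifold. Its tangent space $T_p\cM$ is spanned by $\partial_1p$, $\partial_2p$ and $x^\perp\cdot\nabla p$, and each $p\in\cM$ is even about some point. Let $j\phi(x)$ be the jet of order $11$ of $\phi$ at $x$. A difference of two elements of $\cM$, or a tangent vector, solves on each line a linear differential equation of order $12$ with constant coefficients. It is therefore determined by its jet at one point. Thus $p\mapsto jp(0)$ and $p\mapsto p|_{B_{1/2}}\in L^2(B_{1/2})$ are embeddings of $\cM$. As tangent vectors grow at most linearly, we get
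\begin{equation}\label{eqTwoPatterns}
|p(y)-p'(y)|\le C(1+|x-y|)\|p-p'\|_{L^2(B_{1/2}(x))}\qquad\text{for }p,p'\in\cM.
\end{equation}

We measure the local distance from $v$ to the pattern, and to the kernel of $L$, by
\[
d_v(x)=\operatorname{dist}_X(\tau_xv,\cM),\qquad \cD=\cD(v)=\av{d_v^2+d_v^4},\qquad \cL=\cL(v)=(1+\|v\|_\infty^2)\|Lv\|^2.
\]
An \emph{expression of order $n$} is a map $P(v)(x)=P_0(\tau_xv)$, where $P_0$ is a Borel function on $X$ such that
\[
|P_0(\phi)-P_0(p)|\le C\big(\|\phi-p\|_X+\|\phi-p\|_X^n\big)\qquad\text{for }\phi\in X,\ p\in\cM.
\]
By \eqref{eqX}, this class is stable under convolution with Schwartz functions. It contains every polynomial of degree at most $n$ built from $v$ by products, derivatives and such convolutions. If $P$ vanishes on $\cM$, then $|P(v)|\le C(d_v+d_v^n)$. Since $d_v\le C(1+\|v\|_\infty)$, we then have
\begin{equation}\label{eqVanish}
\|P(v)\|^2\le C\cD\quad\text{if }n\le2,\qquad \|P(v)\|^2\le C(1+\|v\|^2_\infty)\cD\quad\text{if }n=3.
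\end{equation}

For two functionals of $v$, we write $A\simeq B$ if there exist $\kappa\in\R$ and $C>0$ such that
\[
|A(v)-B(v)-\kappa\av{vLv}|\le C\cL^{1/2}\cD^{1/2}\qquad\text{for all }v.
\]
The next lemma allows us to compute as if $Lv=0$.

\begin{lem}\label{lemNegl}
\begin{enumerate}
\item If $P$ is an expression of order $3$ and $\re\av{P(v)Lv}$ is invariant under $O(2)$, then $\re\av{P(v)Lv}\simeq0$.
\item Assume that $\av{W(v)}-\av{W(V)}\simeq B(v)$ and $B\ge\theta\cD-C\cL$ for some $\theta\in\R$. Then for each $\theta'<\theta$ there exists $C'$ such that
\begin{equation}\label{eqCoercive}
\av{W(v)}-\av{W(V)}\ge\theta'\cD-C'\cL\qquad\text{for all }v.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
After taking the real part and averaging over $O(2)$, we may assume that $P$ is real and commutes with all isometries. Then $P(V)$ is $\Gamma$-invariant, so that $\chi_1(D)P(V)=\kappa V$ for some $\kappa$. The expression $\chi_1(D)P(v)-\kappa v$ vanishes on $\cM$, and (1) follows from \eqref{eqVanish}.

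For (2), Young's inequality gives \eqref{eqCoercive} with an additional term $\kappa\av{vLv}$ on the right. If $V=0$, this term is bounded by $C\cL^{1/2}\cD^{1/2}$, so we could have taken $\kappa=0$. If $V\neq0$, we insert $v=V(q\,\cdot)$ with $q$ close to $1$. This gives $0\ge\kappa(1-q^2)\|V\|^2-C(q-1)^2$, and hence $\kappa=0$.
\end{proof}

\section{Rigidity of the patterns}\label{secRigid}

In this section, we control $\cD$ by explicit differential quantities. We define
\[
E(v)=\begin{cases}
(\Delta+3)(\Delta+4)(v^2-2v-6)&\text{if }V=V_h,\\
\big(v^2+|\nabla v|^2-a^2,\ \partial_1v\,\nabla\partial_2v-\partial_2v\,\nabla\partial_1v\big)&\text{if }V=a\cos x_1,\\
(v,v^2)&\text{if }V=0.
\end{cases}
\]
In each case $E$ vanishes on $\cM$. For $V_h$, this holds because $V_h^2-2V_h-6$ has only frequencies of length $\sqrt3$ and $2$. We also have
\begin{equation}\label{eqGrowth}
\|\tau_x\phi\|_X^2\le C+C\,(\omega*|E(\phi)|)(x)\qquad\text{for }\phi\in X.
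\end{equation}
This is clear in the last two cases. In the first one, $\varphi_4*\phi^2=6+\tilde\varphi*E(\phi)$ for a Schwartz function $\tilde\varphi$, and we use $\omega\le C\omega*\varphi_4$ and $\omega*|\tilde\varphi|\le C\omega$.

\begin{lem}\label{lemLiouville}
Let $\phi,\psi\in X$ and $p\in\cM$.
\begin{enumerate}
\item If $L\phi=0$ and $E(\phi)=0$, then $\phi\in\cM$.
\item If $L\psi=0$ and $E'(p)\psi=0$, then $\psi\in T_p\cM$.
\end{enumerate}
\end{lem}

\begin{proof}
We may take $p=V$, and the case $V=0$ is trivial.

Let $V=a\cos x_1$. The gradient of $\phi$ is nonzero on some disc, and its direction is constant there. By analyticity $\phi$ depends on one variable, which gives (1). In (2) we have $\psi\cos x_1=\partial_1\psi\sin x_1$ and $\partial_2^2\psi=0$. Hence $\psi=(s+s'x_2)\sin x_1$ with $s,s'\in\R$, which is a tangent vector.

Let $V=V_h$ and $e(\theta)=(\cos\theta,\sin\theta)$. A tempered solution of $L\phi=0$ is obtained by applying a distribution $T$ on the circle to $\theta\mapsto e^{ie(\theta)\cdot x}$. Up to a constant, the Fourier transform of $\phi^2$ is the push-forward of $T\otimes T$ by
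\[
S(\theta,\theta')=e(\theta)+e(\theta'),\qquad |S|^2=2+2\cos(\theta-\theta').
\]
Over $\{0<|k|<2\}$, the map $S$ is a double covering whose sheets are exchanged by $\theta\leftrightarrow\theta'$. A symmetric distribution is therefore determined there by its push-forward.

If $E(\phi)=0$, the spectrum of $\phi^2$ lies in $\{|k|^2\in\{0,1,3,4\}\}$. Thus any two points of the support of $T$ differ by a multiple of $\pi/3$. Since $\phi$ is bounded by \eqref{eqGrowth}, after a rotation we have $\phi=2\re\sum_{l=1}^3a_le^{ik_l\cdot x}$. The frequencies of length $0$ and $1$ in $E(\phi)=0$ give $\sum|a_l|^2=3$ and $\bar a_1=a_2a_3$, together with its cyclic permutations. Hence $|a_l|^2=a_1a_2a_3=1$ for each $l$, and $\phi$ is a translate of $V_h$.

In (2) the equation is $(\Delta+3)(\Delta+4)(V_h\psi-\psi)=0$. Let $T$ represent $\psi$, and let $T_0=\sum_{l\in\Z/6}\delta_{\theta_l}$ represent $V_h$, where $\theta_{l+1}=\theta_l+\pi/3$. As before, $T_0\otimes T+T\otimes T_0$ vanishes where $\theta-\theta'\notin\frac\pi3\Z$. So $T=\sum T_l$, with $T_l$ supported at $\theta_l$. In coordinates $(s,s')$ centered at $(\theta_l,\theta_{l+1})$, the function $|S|^2-3$ is a nonvanishing multiple of $s-s'$. The equation then gives
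\[
0=(s-s')\big(\delta_0\otimes T_{l+1}+T_l\otimes\delta_0\big)=(sT_l)\otimes\delta_0-\delta_0\otimes(s'T_{l+1}).
\]
Hence $sT_l=\kappa\delta_0$, with $\kappa\in\mathbb C$ independent of $l$. After subtracting a complex multiple of $x^\perp\cdot\nabla V_h$ from $\psi$, we are left with $T=\sum a_l\delta_{\theta_l}$. The frequencies of length $1$ now give $a_l=a_{l-1}+a_{l+1}$. The solutions of this recursion form a space of dimension two, which corresponds to $\partial_1V_h$ and $\partial_2V_h$. Taking real parts proves (2).
\end{proof}

\begin{prop}\label{propRigid}
There exists $C>0$ such that $\cD(v)\le C\big(\|Lv\|^2+\|E(v)\|^2\big)$ for all $v$.
\end{prop}

\begin{proof}
For $\phi\in X$, let $d_0(\phi)=\min_{p\in\cM}\|\phi-p\|_{L^2(B_1)}$, and let $d_1(\phi)$ be the largest value of $\|\phi-p\|_X$ among the minimizers $p$. We write $d_0(x)$ and $d_1(x)$ when $\phi=\tau_xv$. Note that $d_v\le d_1$.

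\textit{Step 1:} We have $\|d_1\|\le C_0\|d_0\|$. Given $x$ and $y$, let $n$ be the integer with $2|y|<n\le2|y|+1$, and set $x_l=x+ly/n$. Let $p_l\in\cM$ be a best approximation of $v$ in $L^2(B_1(x_l))$. Then $\|p_l-p_{l+1}\|_{L^2(B_{1/2}(x_l))}\le d_0(x_l)+d_0(x_{l+1})$, and \eqref{eqTwoPatterns} yields
\[
\|v-p_0\|_{L^2(B_1(x+y))}\le C(1+|y|)\sum_{l=0}^nd_0(x_l).
\]
We square, integrate against $\omega(y)\,dy$ and average in $x$. The claim follows because $\int(1+|y|)^4\omega(y)\,dy<\infty$.

\textit{Step 2:} For all $\theta,B>0$ there exists $C$ such that, if $\|\phi\|_X\le B$,
\begin{equation}\label{eqLocal}
d_0(\phi)\le\theta d_1(\phi)+C\big(\|L\phi\|_{L^2(B_1)}+\|E(\phi)\|_{L^2(B_1)}\big).
\end{equation}
Assume that $\phi_n$ violates \eqref{eqLocal} with $C=n$. Let $t_n=d_0(\phi_n)>0$ be attained at $p_n$. Along a subsequence, $\phi_n\to p\in X$ in $C^\infty_{loc}$. The functions $Lp$ and $E(p)$ vanish on $B_1$, and hence everywhere. By Lemma \ref{lemLiouville}, $p\in\cM$, so $t_n\to0$ and $p_n\to p$. The functions $\psi_n=(\phi_n-p_n)/t_n$ satisfy $\|\psi_n\|_X\le1/\theta$ and are orthogonal to $T_{p_n}\cM$ in $L^2(B_1)$. A limit $\psi\in X$ has norm $1$ in $L^2(B_1)$, is orthogonal to $T_p\cM$, and solves $L\psi=0$ and $E'(p)\psi=0$. This contradicts Lemma \ref{lemLiouville}.

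\textit{Step 3:} At the points where $\omega*|E(v)|\ge1$, \eqref{eqGrowth} gives $d_0^2+d_v^4\le C(\omega*|E(v)|)^2$. At the other points $\|\tau_xv\|_X$ is bounded by a fixed $B$, so that $d_v^4\le Cd_v^2$ and \eqref{eqLocal} applies. With $\theta=1/(2C_0)$, Step 1 gives
\[
\|d_0\|\le\tfrac12\|d_0\|+C(\|Lv\|+\|E(v)\|),\qquad \cD\le C\|d_0\|^2+C\|E(v)\|^2,
\]
and the result follows.
\end{proof}

\section{The reduced problem}\label{secReduced}

We say that the pair $(W,V)$ is \emph{coercive} if \eqref{eqCoercive} holds for some $\theta'>0$ and some $C'$. We say that it is \emph{semi-coercive} if for every $\theta'<0$ it holds with some $C'$. In this section, we show that all the pairs in \eqref{eqRegions} are coercive.

We work with the family
\[
W_\lambda(v)=v^4-\lambda v^3-(30-3\lambda)v^2,\qquad \lambda_*\le\lambda\le15,\qquad \lambda_*=8-2\sqrt6.
\]
Since $\av{V_h^2}=6$, $\av{V_h^3}=12$ and $\av{V_h^4}=90$, the function $a\mapsto\av{W_\lambda(aV_h)}$ has a nondegenerate critical point at $a=1$, with value $6\lambda-90$.

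\subsection{A quartic identity}
For a real polynomial $f$, let $Q[f]=\av{v^2f(-\Delta)(v^2)}$. Four unit vectors of the plane with zero sum form two opposite pairs, a fact which underlies Zygmund's $L^4$ estimate \cite{Zy74}. The next lemma is an algebraic version of this fact which remains valid near the circle. Symmetrized quartic identities for exact eigenfunctions also appear in the spectral bootstrap of Bonifacio and Hinterbichler \cite{BoHi20}.

\begin{lem}\label{lemQuartic}
If $f(0)+f(t)+f(4-t)=0$ for all $t$, then $Q[f]\simeq0$.
\end{lem}

\begin{proof}
Expanding in Fourier series and symmetrizing, we get
\[
Q[f]=\frac13\sum_{\xi_1+\dots+\xi_4=0}\big(f(t_1)+f(t_2)+f(t_3)\big)\prod_{l=1}^4\hat v(\xi_l),
\]
where $t_1=|\xi_2+\xi_3|^2$, $t_2=|\xi_1+\xi_3|^2$ and $t_3=|\xi_1+\xi_2|^2$. Among the polynomials in $\xi_1,\xi_2,\xi_3$, let $\mathcal I$ be the ideal generated by $1-|\xi_l|^2$, $l=1,\dots,4$. Modulo $\mathcal I$, we have $t_1+t_2+t_3=\sum|\xi_l|^2\equiv4$. The Gram determinant of the planar vectors $\xi_1,\xi_2,\xi_3$ is zero. With $s_l=t_l/2-1$, this gives
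\[
0\equiv1+2s_1s_2s_3-s_1^2-s_2^2-s_3^2\equiv\tfrac14t_1t_2t_3.
\]
By assumption, $f(t_1)+f(t_2)+f(4-t_1-t_2)$ is divisible by $t_1t_2(4-t_1-t_2)$. Hence $f(t_1)+f(t_2)+f(t_3)\in\mathcal I$. This means that $Q[f]=\av{P(v)Lv}$ for a cubic differential polynomial $P$, and Lemma \ref{lemNegl} applies.
\end{proof}

\begin{lem}\label{lemPoly}
There exists a polynomial $\varpi(t)=(t-3)^2(t-4)^2g(t)$ such that $g>0$ on $[-1,5]$ and $\varpi(t)+\varpi(4-t)=1$. In particular, $\varpi(0)=\varpi(1)=1$.
\end{lem}

\begin{proof}
Let $h(t)=(t-3)^2(t-4)^2$ and $Tg(t)=(hg)(t)+(hg)(4-t)$. As $h(t)$ and $h(4-t)$ are coprime, symmetrizing B\'ezout's identity gives a polynomial $g_0$ with $Tg_0=1$. The positive function $g_1(t)=1/(h(t)+h(4-t))$ also satisfies $Tg_1=1$. If a polynomial $g_2$ is close enough to $g_1$ on $[-1,5]$, then $g=g_2+(1-Tg_2)g_0$ is positive there, and $Tg=1$.
\end{proof}

We now set
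\[
\alpha=1-\frac\lambda6\in\Big[-\frac32,\frac12\Big),\qquad f_\lambda(t)=\Big(\frac32-\frac\alpha2t(4-t)\Big)\varpi(t),
\]
\[
Y=v^2-2v-6,\qquad \mu=\varphi_R*(\partial_+v)^2.
\]
We have $f_\lambda(0)=3/2$, $f_\lambda(1)=\lambda/4$ and $f_\lambda\ge\varpi/2$ on $[0,4.1]$. The spectrum of $Y$ lies in $\{|k|^2\le4.1\}$. By \eqref{eqPhi}, for all large $R$ we have on this set
\begin{equation}\label{eqLow}
f_\lambda(|k|^2)\ge\tfrac32\hat\varphi_R(k)^2.
\end{equation}

\begin{prop}\label{propIdentity}
For any of the three patterns and any fixed $R\geq4$,
\begin{equation}\label{eqIdentity}
\av{W_\lambda(v)}+90-6\lambda\simeq\av{Yf_\lambda(-\Delta)Y}+\alpha\big(\|\varphi_R*Y\|^2-\|\mu\|^2\big).
\end{equation}
\end{prop}

\begin{proof}
Lemma \ref{lemQuartic} applies to $1-f_\lambda(t)-\alpha(t-t^2/4)$ and gives $\av{v^4}\simeq Q[f_\lambda]+\alpha Q[t-t^2/4]$. Since $f_\lambda(t)-\lambda/4$ is divisible by $1-t$ and $\av v=0$, Lemma \ref{lemNegl} gives
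\[
\av{Yf_\lambda(-\Delta)Y}\simeq Q[f_\lambda]-\lambda\av{v^3}+(\lambda-18)\av{v^2}+54.
\]
Therefore
\begin{equation}\label{eqId1}
\av{W_\lambda(v)}+90-6\lambda\simeq\av{Yf_\lambda(-\Delta)Y}+\alpha\big(Q[t-t^2/4]-12\av{v^2}+36\big).
\end{equation}
Next, we use the pointwise identities
\begin{equation}\label{eqPointwise}
|\nabla v|^2=(1+\Delta/2)v^2-vLv,\qquad \partial_-\big((\partial_+v)^2\big)+\partial_+(v^2)=2\partial_+v\,Lv.
\end{equation}
The first one gives $Q[t-t^2/4]\simeq\|v^2\|^2-\|(\partial_+v)^2\|^2$. The multiplier $h(k)=(1-\hat\varphi_R(k)^2)/|k|^2$ is smooth, and for either sign
\[
\|w\|^2-\|\varphi_R*w\|^2=\av{\overline{\partial_\pm w}\,h(D)\partial_\pm w}.
\]
By the second identity in \eqref{eqPointwise} and Lemma \ref{lemNegl}, the values of this quantity at $w=v^2$ and at $w=(\partial_+v)^2$ are equivalent under $\simeq$. Hence $Q[t-t^2/4]\simeq\|\varphi_R*v^2\|^2-\|\mu\|^2$. We insert this in \eqref{eqId1} and use $\varphi_R*Y=\varphi_R*v^2-6$.
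\end{proof}

Two values of $\lambda$ can be treated at once.

\begin{lem}\label{lemEasy}
The pair $(W_6,V_h)$ is coercive. The pairs $(W_{15},V_h)$ and $(W_{15},0)$ are semi-coercive.
\end{lem}

\begin{proof}
For $\lambda=6$ we have $\alpha=0$. By Lemma \ref{lemPoly}, the right-hand side of \eqref{eqIdentity} is then bounded below by a positive multiple of $\|E(v)\|^2$. We conclude by Proposition \ref{propRigid} and Lemma \ref{lemNegl}. For $\lambda=15$ we have $\alpha=-3/2$, and both patterns have zero energy. The right-hand side of \eqref{eqIdentity} is non-negative for large $R$ by \eqref{eqLow}, and Lemma \ref{lemNegl} applies again.
\end{proof}

\subsection{The transition between hexagons and stripes}
Since $\lambda_*^2-16\lambda_*+40=0$, the stripe pattern $V_s=\sqrt{20-2\lambda_*}\,\cos x_1$ satisfies
\[
\av{W_{\lambda_*}(V_s)}=-\tfrac32(10-\lambda_*)^2=6\lambda_*-90=\av{W_{\lambda_*}(V_h)}.
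\]
At this value $\alpha>0$, and the term $-\alpha\|\mu\|^2$ in \eqref{eqIdentity} has the wrong sign. We compensate for it with the frequencies of $Y$ near the unit circle.

\begin{prop}\label{propTransition}
The pairs $(W_{\lambda_*},V_h)$ and $(W_{\lambda_*},V_s)$ are semi-coercive.
\end{prop}

\begin{proof}
Let $\lambda=\lambda_*$, $V\in\{V_h,V_s\}$ and $M_0=\av{V^2}=\av{|\nabla V|^2}$. We take $R$ large and define
\[
M=\varphi_R*|\nabla v|^2,\qquad \zeta=\bar\mu/M,\qquad \xi=\varphi_R*\zeta,
\]
with $\zeta=0$ where $M=0$. As $\varphi_R\ge0$, we have $|\zeta|\le1$ and $|\xi|\le1$.

\textit{Step 1: the main terms.} Since $f_\lambda>0$ on $[0,3)$ and $f_\lambda(1)=\lambda/4$, there exists a real $g\in C_c^\infty((1/2,3/2))$ with $g(1)=1$ and $\frac\lambda4tg(t)^2\le f_\lambda(t)$ on $[0,4.1]$. The supports of $g(|k|^2)$ and $\hat\varphi_R$ are disjoint. By \eqref{eqLow}, the right-hand side of \eqref{eqIdentity} is thus at least
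\begin{equation}\label{eqThree}
(\alpha+\tfrac32)\|\varphi_R*Y\|^2-\alpha\|\mu\|^2+\tfrac\lambda4\|g(-\Delta)\partial_+Y\|^2.
\end{equation}
By \eqref{eqPointwise}, $\|\varphi_R*Y\|^2\ge\|(1+\Delta/2)\varphi_R*Y\|^2\simeq\|M-6\|^2$. Jensen's inequality gives $\|\xi\partial_+v\|^2\le\av{M|\zeta|^2}$, and we also have $\av{\xi(\partial_+v)^2}=\av{M|\zeta|^2}$. Hence
\[
\tfrac14\|g(-\Delta)\partial_+Y\|^2\ge-\re\av{\xi\,\partial_+v\;g(-\Delta)\partial_+Y}-\|\xi\partial_+v\|^2\ge\av{M|\zeta|^2}-\mathcal R,
\]
where
\[
\mathcal R=\re\av{\xi\,\partial_+v\,\big(g(-\Delta)\partial_+Y+2\partial_+v\big)}.
\]
Up to $-\lambda\mathcal R$ and a term $\simeq0$, the quantity \eqref{eqThree} is therefore bounded below by the mean of
\begin{multline*}
(\alpha+\tfrac32)(M-6)^2+(\lambda M-\alpha M^2)|\zeta|^2\\
=(\alpha+\tfrac32)(1-|\zeta|^2)(M-6)^2+\tfrac32|\zeta|^2(M-10+\lambda)^2\ge0.
\end{multline*}
The equality uses $\lambda^2-16\lambda+40=0$.

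\textit{Step 2: the structure of $\mathcal R$.} Write $g(t)=1+(1-t)\tilde g(t)$ and $w=\tilde g(-\Delta)\partial_+Y$. Then $g(-\Delta)\partial_+Y+2\partial_+v=2v\partial_+v+Lw$. Moreover,
\begin{align*}
v(\partial_+v)^2&=(\partial_+v)^2Lv-\tfrac13\partial_-\big((\partial_+v)^3\big),\\
\partial_+v\,Lw&=-\partial_+w\,Lv+\partial_+(wLv)+\dv\big(\partial_+v\,\nabla w-w\nabla\partial_+v\big).
\end{align*}
It follows that
\begin{equation}\label{eqR}
\mathcal R=\re\av{\xi P(v)Lv}-\re\av{\nabla\xi\cdot J(v)},\qquad P(v)=2(\partial_+v)^2-\partial_+w.
\end{equation}
Here $J$ is a polynomial expression of degree $3$. It does not depend on $R$, and it is odd whenever $v$ is even.

For $p\in\cM$ we have $M(p)=M_0$, and so
\[
M_0|\zeta(\phi)-\zeta(p)|\le|M(\phi)-M_0|+|\mu(\phi)-\mu(p)|.
\]
Thus $\zeta$ and $\xi$ are bounded expressions of order $2$, and $\xi P$ is an expression of order $2$. Under rotations, $\xi$ and $P$ are multiplied by opposite phases, and under $x_2\mapsto-x_2$ both are conjugated. By Lemma \ref{lemNegl}, the first term in \eqref{eqR} is $\simeq0$ for each fixed $R$.

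\textit{Step 3: the second term in \eqref{eqR}.} In this step the constants do not depend on $R$. The spectrum of $\xi$ lies in $\{|k|\le1/4\}$, so we may replace $J$ by $\chi_0(D)J$. For $p\in\cM$ we have $\chi_0(D)J(p)=\av{J(p)}=0$ by parity. Hence $|\chi_0(D)J(v)|\le C(d_v+d_v^3)$, and
\[
|\av{\nabla\xi\cdot J(v)}|\le C\|\nabla\xi\|\,\cD^{1/2}+C\|\nabla\xi\|_\infty\cD.
\]
We have $\|\nabla\xi\|_\infty\le C/R$. Since $|M_0\zeta-\bar\mu|\le|M-M_0|$, we also have
\[
M_0\|\nabla\xi\|\le CR^{-1}\|M-M_0\|+\|\nabla\mu\|.
\]
By \eqref{eqVanish}, $\|M-M_0\|\le\|\chi_0(D)|\nabla v|^2-M_0\|\le C\cD^{1/2}$. By \eqref{eqPointwise} and \eqref{eqVanish},
\[
\|\nabla\mu\|=\|\partial_-\mu\|\le\|\nabla\varphi_R*(\chi_0(D)v^2-M_0)\|+2\|\nabla v\|_\infty\|Lv\|\le CR^{-1}\cD^{1/2}+C\cL^{1/2}.
\]
Altogether, $|\av{\nabla\xi\cdot J(v)}|\le CR^{-1}\cD+CR\cL$.

We have shown that $\av{W_\lambda(v)}-\av{W_\lambda(V)}\simeq B_R(v)$ for a functional $B_R\ge-CR^{-1}\cD-CR\cL$, with $C$ independent of $R$. Since $R$ can be taken arbitrarily large, Lemma \ref{lemNegl} gives the result.
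\end{proof}

\subsection{Coercivity in the three regions}
To treat $\Omega_s$, we need one coercive pair for stripes. It is provided by Bochner's formula.

\begin{lem}\label{lemStripe}
For $a>0$, the pair $(v^4-\frac32a^2v^2,\ a\cos x_1)$ is coercive.
\end{lem}

\begin{proof}
Let $H=\nabla^2v$, $P=v^2+|\nabla v|^2$ and
\[
S=|\nabla v|^2|H|^2-|H\nabla v|^2=|\partial_1v\,\nabla\partial_2v-\partial_2v\,\nabla\partial_1v|^2.
\]
Integration by parts and Lemma \ref{lemNegl} give $\|\nabla v\|^2\simeq\|v\|^2$, $3\av{v^2|\nabla v|^2}\simeq\av{v^4}$ and
\[
\av{|\nabla v|^4}\simeq\av{v^2|\nabla v|^2}-2\av{v\,H\nabla v\cdot\nabla v}.
\]
Multiplying $\frac12\Delta|\nabla v|^2=|H|^2-|\nabla v|^2+\nabla v\cdot\nabla Lv$ by $|\nabla v|^2$, we also get $\av{|\nabla v|^4}\simeq\av S+3\|H\nabla v\|^2$. As $\nabla P=2(H\nabla v+v\nabla v)$, these relations imply
\[
\av{v^4}-\av{|\nabla v|^4}\simeq\tfrac38\|\nabla P\|^2+\tfrac12\av S.
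\]
Expanding $\|P-a^2\|^2$, we arrive at
\[
\tfrac83\av{v^4-\tfrac32a^2v^2+\tfrac38a^4}\simeq\|P-a^2\|^2+\tfrac38\|\nabla P\|^2+\tfrac12\av S\ge\tfrac12\|E(v)\|^2.
\]
We conclude by Proposition \ref{propRigid} and Lemma \ref{lemNegl}.
\end{proof}

\begin{prop}\label{propCoercive}
For $(b,c)\in\Omega_h\cup\Omega_s\cup\Omega_0$, the pair $(W,V)$ given by \eqref{eqF} and \eqref{eqRegions} is coercive.
\end{prop}

\begin{proof}
Coercivity is preserved when $(W,V)$ is replaced by $(a^{-4}W(a\,\cdot),V/a)$ with $a>0$, and this leaves $c/b^2$ unchanged. For a fixed $V$, a convex combination of a coercive and a semi-coercive $W$ is coercive, provided that the first has positive weight.

The function $(30-3\lambda)/\lambda^2$ decreases on $(0,20)$. It equals $\rho_*$ at $\lambda_*$ and $-1/15$ at $15$. In $\Omega_h$ we can therefore scale to $(W_\lambda,V_h)$ with $\lambda_*<\lambda<15$. Then $W_\lambda$ is such a combination of $W_6$ with $W_{\lambda_*}$ or $W_{15}$.

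In $\Omega_s$ we scale to $c=30-3\lambda_*$, so that $0\le b<\lambda_*$ and $V=V_s$. Then $W$ is a combination of $v^4-cv^2$ and $W_{\lambda_*}$.

In $\Omega_0$ we scale to $c=-15$, so that $0\le b<15$. Then $W$ is a combination of $v^4+15v^2$, which is coercive by Proposition \ref{propRigid}, and $W_{15}$.

The result now follows from Lemma \ref{lemEasy}, Proposition \ref{propTransition} and Lemma \ref{lemStripe}.
\end{proof}

\section{The weak segregation limit}\label{secLimit}

In this section, we pass from the reduced problem to $\cF$. We fix $(b_0,c_0)$ in one of the three regions, with its polynomial $W_0$ and its pattern $V$. We assume that
\[
\eta=\delta+|b-b_0|+|c-c_0|
\]
is small. The constants may depend on $(b_0,c_0)$, but not on $(\delta,b,c)$.

\subsection{Existence of the crystal}
We first construct the candidate by a Lyapunov--Schmidt reduction.

\begin{lem}\label{lemExist}
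Let $V\ne0$. For small $\eta$, the function $(U,q)\mapsto\cF(U(q\,\cdot))$, defined for admissible $\Gamma$-invariant $U$ and $q>0$, has a critical point of the form
\[
U=a(V+\delta Z),\qquad q=1+O(\delta^2).
\]
The function $Z$ has no frequency of length $1$ and is bounded in every $C^n$. Moreover, $a=1+O(\eta)$, and $aV$ differs by $O(\delta)$ from the pattern of $(b,c)$.
\end{lem}

\begin{proof}
Let $\mathcal H$ be the space of admissible $\Gamma$-invariant functions of class $H^4_{loc}$ which are orthogonal to $V$, and let $\Pi$ be the projection on the corresponding frequencies. With $Z\in\mathcal H$ and $q=1+\delta^2s$, the equations for a critical point are
\begin{gather*}
2\delta^{-1}\fm(q)a\|V\|^2+\av{W'(U)V}=0,\qquad 2aZ+\fm(q|D|)^{-1}\Pi W'(U)=0,\\
\delta^{-2}\fm'(q)\|V\|^2+\av{Z\,|D|\fm'(q|D|)Z}=0.
\end{gather*}
As $\fm(1)=\fm'(1)=0$, they extend smoothly to $\delta=0$. At $\eta=0$, the first equation reads $\frac d{da}\av{W_0(aV)}=0$, and $a=1$ is a simple root. The second equation then determines $Z$, and the third determines $s$ because $\fm''(1)=8$. The Jacobian in $(a,Z,s)$ is triangular and invertible, so the implicit function theorem applies. The bounds in $C^n$ follow by iterating the second equation.
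\end{proof}

\subsection{Removal of the linear terms}
The higher harmonics $\delta Z$ perturb the reduced energy by a small local term. An error of size $\eta\cD^{1/2}$ could not be absorbed, so we show that the error is in fact of size $\eta\cD$. This is done by subtracting a divergence. Null Lagrangians play a related role for point charges in \cite{MuSi26}.

If $G$ is a function of the jet of order $n$, we write $G[v](x)$ for its value on the jet of $v$ at $x$. We fix a smooth retraction $\pi$ onto $\cM$, defined near the set $\{jp(0):p\in\cM\}$, so that $\pi(jp(0))=p$. We also fix a smooth cutoff $\vartheta$, compactly supported in the domain of $\pi$ and equal to $1$ near this set.

\begin{lem}\label{lemLinear}
Let $V\neq0$, and let $G$ be a smooth, compactly supported, $O(2)$-invariant function of the jet of order $n$. Assume that $(s,t)\mapsto\av{G[sV(t\,\cdot)]}$ has a critical point at $(1,1)$. Then
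\[
|\av{G[v]}-\av{G[V]}|\le C_n\|G\|_{C^{n+2}}\,\cD(v).
\]
\end{lem}

\begin{proof}
We normalize $\|G\|_{C^{n+2}}=1$. For $p\in\cM$, the linearization has the form $G'[p]\psi=\sum_{|I|\le n}G_I[p]\partial^I\psi$. Integrating by parts in a fixed order, we write
\begin{equation}\label{eqTheta}
G'[p]\psi=e_p\psi+\dv\Theta(p,\psi).
\end{equation}
The components of $\Theta$ are sums of terms $\pm\partial^{I'}(G_I[p])\,\partial^{I''}\psi$ with $|I'|+|I''|=|I|-1$.

\textit{Step 1:} We claim that
\begin{equation}\label{eqMeans}
\begin{gathered}
\varphi_4*G[p]=\av{G[V]},\qquad \varphi_4*(e_p\psi)=0\quad\text{for }\psi\in X,\\
\varphi_4*\Theta(p,\psi)=0\quad\text{for }\psi\in T_p\cM.
\end{gathered}
\end{equation}
Call a function $p$-periodic if it is invariant under the translations preserving $p$. Its nonzero frequencies have length at least $1$, which gives the first identity. The Euler--Lagrange expression $e_V$ is $\Gamma$-invariant, and $\av{e_VV}=0$ by criticality in $s$. Hence the frequencies of $e_p$ have length $0$ or at least $\sqrt3$, which gives the second identity.

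For the third one, we choose the origin so that $p$ is even. The linear form
\[
B\mapsto\frac d{dt}\Big|_{t=0}\av{G[p((I+tB)\,\cdot)]}
\]
on $2\times2$ matrices is zero. Indeed, it vanishes at $B=I$ by assumption. For hexagons, it is invariant under conjugation by a dihedral group of order $12$, so it is a multiple of the trace. For stripes, $p((I+tB)\,\cdot)$ is a rotated and dilated copy of $p$. By the chain rule, the vanishing of this form means that
\[
G'[p](x_i\partial_lp)=x_i\partial_l(G[p])+S_{il},
\]
where $S_{il}$ is $p$-periodic with zero mean. On the other hand,
\[
\Theta(p,x_i\partial_lp)=x_i\Theta(p,\partial_lp)+P_{il},
\]
where $P_{il}$ is a $p$-periodic vector field. By \eqref{eqTheta}, $S_{il}=\Theta_i(p,\partial_lp)+\dv P_{il}$, so that $\Theta(p,\partial_lp)$ has zero mean. Since $G_I[p]$ has parity $(-1)^{|I|}$, the field $P_{il}$ is odd and also has zero mean. Thus $\Theta(p,\partial_lp)$ and $\Theta(p,x_i\partial_lp)$ have spectrum in $\{|k|\ge1\}$. This proves \eqref{eqMeans}.

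\textit{Step 2:} When $jv(y)$ lies in the domain of $\pi$, let $p_y=\tau_{-y}\pi(jv(y))\in\cM$. The derivative $\partial_{y_i}p_y$ belongs to $T_{p_y}\cM$. After translation by $y$, it is a smooth function of the jet of order $12$ of $v$ at $y$, affine in the highest derivatives, and it vanishes when $v\in\cM$. On the support of $\vartheta(jv)$ we therefore have
\begin{equation}\label{eqPy}
\|\tau_y(v-p_y)\|_X+\|\tau_y\partial_{y_i}p_y\|_X\le Cd_v(y).
\end{equation}
Define the periodic vector field
\[
\Psi(y)=\vartheta(jv(y))\int\varphi_4(x-y)\,\Theta(p_y,v-p_y)(x)\,dx.
\]
It suffices to prove that
\begin{equation}\label{eqDiv}
\big|\varphi_4*G[v]-\av{G[V]}-\dv\Psi\big|\le Cd_v^2,
\end{equation}
and then to take the mean. By \eqref{eqX} and \eqref{eqPy}, each term on the left is bounded by $C(1+d_v)^2$. So we may assume that $d_v(y)$ is small, and that $\vartheta(jv)=1$ near $y$. Taylor's formula at $p_y$, together with \eqref{eqTheta} and \eqref{eqMeans}, gives
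\[
(\varphi_4*G[v])(y)=\av{G[V]}+\int\varphi_4(x-y)\dv_x\Theta(p_y,v-p_y)(x)\,dx+O(d_v(y)^2).
\]
In $\dv\Psi$, the derivative of $\varphi_4$ produces the same integral. The derivative of the second argument of $\Theta$ produces $-\sum_i\int\varphi_4(x-y)\Theta_i(p_y,\partial_{y_i}p_y)\,dx$, which is zero by \eqref{eqMeans}. The derivative of the first argument is $O(d_v(y)^2)$ by \eqref{eqPy}. This proves \eqref{eqDiv}.
\end{proof}

\subsection{Identification of the ground states}
We can now prove the main results.

\begin{proof}[Proof of Theorem \ref{thmGeneral}]
By compactness of $K$, it is enough to argue for small $\eta$. On each torus, $\cF$ has a minimizer by the direct method. We must show that its energy is at least that of the function $U(q\,\cdot)$ of Lemma \ref{lemExist}, with equality only for a copy of this function. If $V=0$, we take $a=q=1$ and $Z=0$.

\textit{Step 1: normalization.} For both values of $\sigma$, we have
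\[
\fm(qs)=c_1\fm(s)+c_2(1-s^2)+\fm(q),\qquad c_1=1+O(\delta^2),\quad c_2=O(\delta^2),
\]
with $c_1,c_2$ independent of $s$. Consequently,
\[
\tilde\cF(u):=\cF(au(q\,\cdot))=\av{u\,\fn u}+\langle\tilde W(u)\rangle,\qquad \fn=\frac\nu\delta\fm(|D|)+\eps L.
\]
Here $\nu=1+O(\eta)$, $\eps=O(\delta)$, and $\tilde W-W_0$ is a combination of $u^2,u^3,u^4$ with coefficients $O(\eta)$. The candidate becomes $\tilde U=V+\delta Z$. Since $\fn V=0$, it satisfies
\begin{equation}\label{eqEL}
2\fn(\delta Z)+\tilde W'(V+\delta Z)=\Lambda,
\end{equation}
where $\Lambda$ is a constant, equal to $0$ if $\sigma=0$.

\textit{Step 2: the higher harmonics as a function of $v$.} The function $A=(-\Delta)^{-\sigma}Z$ is $\Gamma$-invariant, so $V\circ T\mapsto A(T0)$ is a well defined smooth function on $\cM$. Using $\pi$ and $\vartheta$, and averaging over $O(2)$, we extend it to an invariant function $H$ of the jet of order $11$, bounded in every $C^n$. Then $H[V\circ T]=A\circ T$. If $V=0$ we take $H=0$. Let $\vartheta_1\in C_c^\infty(\R)$ equal $1$ near $[0,\max_{p\in\cM}\|p\|_X^2]$, and set
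\[
A(v)(x)=\vartheta_1(\|\tau_xv\|_X^2)H[v](x),\qquad z=\delta(-\Delta)^\sigma A(v),\qquad N=\nu L^2A(v)+\eps Lz.
\]
The derivatives act boundedly on $X$. Hence $z/\delta$ and $N$ are bounded expressions of order $1$, uniformly in the parameters, and they commute with isometries. For $v=V$ we have $z=\delta Z$ and $N=\fn z$. In general $z$ is admissible, and $N=\fn z$ up to an additive constant when $\sigma=1$.

Consider the density
\[
P(v)=\eps vLv+zN+\tilde W(v+z)-W_0(v).
\]
We claim that
\begin{equation}\label{eqP}
|\av{P(v)}-\av{P(V)}|\le C\eta\cD.
\end{equation}
This is clear if $V=0$. Otherwise, at the points where $d_v$ is below a fixed small constant, the cutoff $\vartheta_1$ plays no role. There $P(v)=G[v]$, for a compactly supported invariant function $G$ of the jet of order $15$ with $\|G\|_{C^{17}}\le C\eta$. At the other points, $|P(v)|+|G[v]|\le C\eta d_v^4$. It remains to check the assumption of Lemma \ref{lemLinear}. For $v=sV(t\,\cdot)$ with $(s,t)$ close to $(1,1)$, we have
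\[
\av{G[v]}=\tilde\cF(v+z)-\av{W_0(sV)}-\frac\nu\delta\fm(t)\|v\|^2-2\Big(\frac\nu\delta\fm(t)+\eps(1-t^2)\Big)\av{vz}.
\]
The first term is critical at $(1,1)$ by Lemma \ref{lemExist}, because $v+z$ is a dilate of an admissible $\Gamma$-invariant function. The second and third terms are also critical there. The last term is a product of two factors which vanish at $(1,1)$. This proves \eqref{eqP}.

\textit{Step 3: splitting of a minimizer.} Let $u$ minimize $\tilde\cF$ on some torus. Let $0\le\chi\le1$ be a smooth multiplier, radial, supported in $\cA$, and equal to $1$ on $\cA'=\{0.995\le|k|\le1.005\}$. We write
\[
u=v+z+r,\qquad v=\chi(D)u.
\]
By Proposition \ref{propBound},
\begin{equation}\label{eqSup}
\delta\|v\|_\infty^2\le C\delta^{1/2}.
\end{equation}
The symbol of $\fn$ is at least $c_3/\delta$ outside $\cA'$, for some $c_3>0$, and at least $-C\delta$ on $\cA'$. In particular, $\av{v\,\fn(u-v)}\ge0$. On $\cA'$ we have $\hat r=-\hat z$. Since $\chi(D)z$ vanishes on $\cM$, \eqref{eqVanish} gives $\|\chi(D)z\|^2\le C\delta^2\cD$. Therefore
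\begin{equation}\label{eqr}
\av{r\,\fn r}\ge\frac{c_3}\delta\|r\|^2-C\delta\cD.
\end{equation}
As $\tilde W''$ is bounded below, $\tilde W(u)\ge\tilde W(v+z)+\tilde W'(v+z)r-Cr^2$. Recalling that $z$ and $r$ have zero mean when $\sigma=1$, we obtain
\begin{equation}\label{eqSplit}
\tilde\cF(u)\ge\frac\nu\delta\av{v\,\fm(|D|)v}+\av{W_0(v)}+\av{P(v)}+\av{rS(v)}+\av{r\,\fn r}-C\|r\|^2,
\end{equation}
where $S(v)=2N+\tilde W'(v+z)-\Lambda$. This is an expression of order $3$, and it vanishes on $\cM$ by \eqref{eqEL}. By \eqref{eqVanish},
\begin{equation}\label{eqS}
|\av{rS(v)}|\le\frac{c_3}{4\delta}\|r\|^2+C\delta(1+\|v\|_\infty^2)\cD.
\end{equation}

\textit{Step 4: absorption.} We have $\tilde\cF(\tilde U)=\av{W_0(V)}+\av{P(V)}$ and $\nu\av{v\,\fm(|D|)v}\ge\frac12\|Lv\|^2$. We insert \eqref{eqP}, \eqref{eqr}, \eqref{eqS} and Proposition \ref{propCoercive} in \eqref{eqSplit}, and we use \eqref{eqSup}. For some $\theta>0$ depending only on $(b_0,c_0)$, this yields
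\[
\tilde\cF(u)-\tilde\cF(\tilde U)\ge\frac{1-C\delta^{1/2}}{2\delta}\|Lv\|^2+\big(\theta-C\eta-C\delta^{1/2}\big)\cD+\frac{c_3}{2\delta}\|r\|^2.
\]
For small $\eta$, independently of the torus, the three coefficients are positive. Hence $\tilde\cF(u)\ge\tilde\cF(\tilde U)$. In case of equality, $\cD=0$ and $r=0$. Then $v=V\circ T$ for an isometry $T$, and $u=v+z=\tilde U\circ T$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmHex} and \ref{thmSharp}]
Let $\delta=\gamma-2$ and $\Phi(x)=m-\sqrt6\,m^*u(\sqrt\gamma\,x)$. Then $\av\Phi=m$ if and only if $\av u=0$, and
\[
\cE_{m,\gamma}(\Phi)=\frac14(1-m^2)^2+\frac{\delta^2}{\gamma^2}\cF(u)\qquad\text{with}\quad\sigma=1,\quad b=\sqrt{8/3}\,\beta,\quad c=1-\beta^2.
\]
The ratio $c/b^2=\frac38(\beta^{-2}-1)$ is decreasing in $\beta$. It equals $\rho_*$ at $\beta_1$ and $-1/15$ at $\beta_2$. The intervals $[0,\beta_1)$, $(\beta_1,\beta_2)$ and $(\beta_2,\infty)$ are thus mapped into $\Omega_s$, $\Omega_h$ and $\Omega_0$, respectively. In $\Omega_h$, \eqref{eqRegions} gives $\sqrt6\,V=\frac15\big(\beta+\sqrt{5-4\beta^2}\big)V_h$. Both theorems now follow from Theorem \ref{thmGeneral}.
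\end{proof}

\appendix
\section{A local bound for minimizers}\label{secBound}

We prove here the estimate used in \eqref{eqSup}.

\begin{prop}\label{propBound}
Let $(b,c)$ lie in a bounded set and let $0<\delta\le1$. There exists $C>0$, independent of $\delta$ and of the torus, such that every minimizer $u$ of $\cF$ on a torus satisfies
\[
\sup_{x\in\R^2}\|u\|_{L^4(B_1(x))}\le C\delta^{-1/4}.
\]
\end{prop}

\begin{proof}
By elliptic regularity, $f=\sqrt\delta\,u$ is smooth. It solves
\[
\fm(|D|)f-\Lambda+P(f)=0,\qquad P(f)=2f^3-\tfrac32b\sqrt\delta f^2-c\delta f,
\]
where $\Lambda$ is a constant, equal to $0$ if $\sigma=0$. Note that $fP(f)\ge f^4-C\delta f^2$. Set
\[
N=\sup_x\|f\|_{L^4(B_1(x))},\qquad R=\delta^{-1/2}+C_0(1+N),\qquad \rho(x)=e^{-\sqrt{1+|x-x_0|^2/R^2}},
\]
where $x_0$ is arbitrary and $C_0$ is a large constant. Then $|\nabla^l\rho|\le CR^{-l}\rho$ for $l=1,2$. We claim that
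\begin{equation}\label{eqWeighted}
\int\rho f\,\big(\fm(|D|)f-\Lambda\big)\ge-CR^{-2}\int\rho f^2-\frac12\int\rho f^4.
\end{equation}

If $\sigma=0$, the left-hand side equals
\[
\int Lf\,L(\rho f)\ge\frac12\int\rho(Lf)^2-CR^{-2}\int\rho(f^2+|\nabla f|^2).
\]
Since $\int\rho|\nabla f|^2\le C\int\rho(f^2+(Lf)^2)$, the claim follows for large $C_0$.

If $\sigma=1$, let $h=(-\Delta)^{-1}f-f-\Lambda$. Then $Lf=-\Delta h$ and $\fm(|D|)f-\Lambda=Lh$. The left-hand side of \eqref{eqWeighted} equals
\begin{align*}
\int h\,L(\rho f)&=\int\Big(\rho|\nabla h|^2-\tfrac12h^2\Delta\rho-2f\nabla\rho\cdot\nabla h-fh\Delta\rho\Big)\\
&\ge\frac12\int\rho|\nabla h|^2-CR^{-2}\int\rho(f^2+h^2).
\end{align*}
On each unit disc $B$, we test the equation $h=-\Delta h-P(f)$ against a fixed bump function and apply the Poincar\'e inequality. Since $(\int_B|f|^3)^2\le CN^2\int_Bf^4$, we get
\[
\int_Bh^2\le C\int_B\big(|\nabla h|^2+f^2+N^2f^4\big).
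\]
The weight $\rho$ varies by a bounded factor on unit discs, so the same inequality holds for the integrals over $\R^2$ against $\rho$. This proves \eqref{eqWeighted} for large $C_0$.

Multiplying the equation by $\rho f$ and using \eqref{eqWeighted}, we find $\int\rho f^4\le C\delta\int\rho f^2$. By the Cauchy--Schwarz inequality, $\int\rho f^4\le C\delta^2R^2$. Taking the supremum over $x_0$ gives $N^4\le C\delta+C\delta^2N^2$, and hence $N^4\le C\delta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AlChOt09}
G.~Alberti, R.~Choksi, and F.~Otto.
Uniform energy distribution for an isoperimetric problem with long-range interactions.
{\em J. Amer. Math. Soc.}, 22:569--605, 2009.

\bibitem{BlLe15}
X.~Blanc and M.~Lewin.
The crystallization conjecture: a review.
{\em EMS Surv. Math. Sci.}, 2:255--306, 2015.

\bibitem{BoHi20}
J.~Bonifacio and K.~Hinterbichler.
Bootstrap bounds on closed Einstein manifolds.
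{\em J. High Energy Phys.}, 2020(10):069, 2020.

\bibitem{BoPeTh14}
D.~P. Bourne, M.~A. Peletier, and F.~Theil.
Optimality of the triangular lattice for a particle system with Wasserstein interaction.
{\em Comm. Math. Phys.}, 329:117--140, 2014.

\bibitem{ChMaWi11}
R.~Choksi, M.~Maras, and J.~F. Williams.
2D phase diagram for minimizers of a Cahn--Hilliard functional with long-range interactions.
{\em SIAM J. Appl. Dyn. Syst.}, 10:1344--1362, 2011.

\bibitem{DaRu24}
S.~Daneri and E.~Runa.
A rigorous approach to pattern formation for isotropic isoperimetric problems with competing nonlocal interactions.
{\em arXiv:2406.13773}, 2024.

\bibitem{GoMuSe14}
D.~Goldman, C.~B. Muratov, and S.~Serfaty.
The $\Gamma$-limit of the two-dimensional Ohta--Kawasaki energy. Droplet arrangement via the renormalized energy.
{\em Arch. Ration. Mech. Anal.}, 212:445--501, 2014.

\bibitem{IgZo20}
R.~Ignat and H.~Zorgati.
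Dimension reduction and optimality of the uniform state in a phase-field-crystal model involving a higher-order functional.
{\em J. Nonlinear Sci.}, 30:261--282, 2020.

\bibitem{LeSh24}
S.~Le~Coz and B.~Shakarov.
Ground states on a fractured strip and one dimensional reduction.
{\em arXiv:2411.18187}, 2024.

\bibitem{MoSt14}
M.~Morini and P.~Sternberg.
Cascade of minimizers for a nonlocal isoperimetric problem in thin domains.
{\em SIAM J. Math. Anal.}, 46:2033--2051, 2014.

\bibitem{Mu93}
S.~M\"uller.
Singular perturbations as a selection criterion for periodic minimizing sequences.
{\em Calc. Var. Partial Differential Equations}, 1:169--204, 1993.

\bibitem{MuSi26}
C.~B. Muratov and T.~M. Simon.
Rigidity of the Abrikosov lattice.
{\em arXiv:2612.10083}, 2026.

\bibitem{OhKa86}
T.~Ohta and K.~Kawasaki.
Equilibrium morphology of block copolymer melts.
{\em Macromolecules}, 19:2621--2632, 1986.

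\bibitem{Op26}
OpenAI.
Triangular minimality for planar Coulomb renormalized energy.
Preprint, github.com/openai/math, 2026.

\bibitem{Re26}
D.~Reggiani.
Global minimality of lamellae for isotropic Ohta--Kawasaki and Yukawa energies.
{\em arXiv:2610.08485}, 2026.

\bibitem{ReWe03}
X.~Ren and J.~Wei.
On energy minimizers of the diblock copolymer problem.
{\em Interfaces Free Bound.}, 5:193--238, 2003.

\bibitem{ShChNa15}
D.~Shirokoff, R.~Choksi, and J.-C. Nave.
Sufficient conditions for global minimality of metastable states in a class of non-convex functionals: a simple approach via quadratic lower bounds.
{\em J. Nonlinear Sci.}, 25:539--582, 2015.

\bibitem{SwHo77}
J.~Swift and P.~C. Hohenberg.
Hydrodynamic fluctuations at the convective instability.
{\em Phys. Rev. A}, 15:319--328, 1977.

\bibitem{TeTzVi14}
S.~Terracini, N.~Tzvetkov, and N.~Visciglia.
The nonlinear Schr\"odinger equation ground states on product spaces.
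{\em Anal. PDE}, 7:73--96, 2014.

\bibitem{Th06}
F.~Theil.
A proof of crystallization in two dimensions.
{\em Comm. Math. Phys.}, 262:209--236, 2006.

\bibitem{BeWi17}
J.~B. van~den Berg and J.~F. Williams.
Validation of the bifurcation diagram in the 2D Ohta--Kawasaki problem.
{\em Nonlinearity}, 30:1584--1638, 2017.

\bibitem{Zy74}
A.~Zygmund.
On Fourier coefficients and transforms of functions of two variables.
{\em Studia Math.}, 50:189--201, 1974.

\end{thebibliography}

\end{document}
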